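\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bs}{\backslash}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\af}{\mathfrak a}
\newcommand{\lf}{\mathfrak l}
\newcommand{\hf}{\mathfrak h}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\Oc}{\mathcal O}
\newcommand{\ol}{\overline}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pr}{\operatorname{pr}}

\title[Eigenfunctions and minimality]{Square integrable eigenfunctions in higher rank force a full limit set}
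\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a Zariski dense discrete subgroup of a simple Lie group $G$ of real rank at least two. It is shown that if $\Gamma\bs G/K$ carries a square integrable joint eigenfunction of the invariant differential operators, then $\Gamma$ acts minimally on the Furstenberg boundary. Moreover, $\Gamma$ then has no wandering point at infinity in the geodesic or the maximal Satake compactification. The eigenvalue is arbitrary, and no finiteness, regularity or transversality is required of $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the identity component of a real algebraic group with simple Lie algebra, $K$ a maximal compact subgroup, and $\Gamma\subseteq G$ a discrete subgroup. The algebra $\mathbb D(G/K)$ of invariant differential operators acts on the locally symmetric space $Z=\Gamma\bs G/K$. The first question about the spectral decomposition of $L^2(Z)$ is whether it has a discrete part, that is, whether $\mathbb D(G/K)$ has a joint eigenfunction in $L^2(Z)$. Let $P=MAN$ be a minimal parabolic subgroup. Joint eigenvalues are parametrized by $\lambda\in\af_\C^*$ modulo the Weyl group. They are called \emph{principal} if $\lambda$ is imaginary, and \emph{exceptional} otherwise.

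Geometrically finite hyperbolic manifolds of infinite volume have no principal eigenvalues \cite{Pat,LP}, but they can have exceptional ones. In higher rank, Weich and Wolf \cite{WW} proved that there are no principal eigenvalues if $\Gamma$ has a wandering point in the boundary of the geodesic or the maximal Satake compactification. They asked whether infinite volume suffices.

Less is known about exceptional eigenvalues. For Zariski dense $\Gamma$ of infinite covolume in higher rank, the bottom of the Laplace spectrum is not an eigenvalue \cite{EFLO} (see also \cite{EO}); the proof uses the positivity of the eigenfunction. All exceptional spectrum is absent when $L^2(\Gamma\bs G)$ is tempered, which is known under conditions on the limit cone \cite{LWW,Wolf}. However, there are Zariski dense Anosov subgroups for which temperedness fails \cite{FO}. We decide the question for every Zariski dense group \emph{of the second kind}, by which we mean that its limit set is a proper subset of $G/P$.

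\begin{theorem}\label{main}
Assume that $G$ has real rank at least two and that $\Gamma$ is Zariski dense. If $L^2(Z)$ contains a non-zero joint eigenfunction of $\mathbb D(G/K)$, then:
\begin{enumerate}[(i)]
\item every $\Gamma$-orbit in $G/P$ is dense;
\item no boundary point of the geodesic or of the maximal Satake compactification of $G/K$ is wandering for $\Gamma$.
\end{enumerate}
\end{theorem}

Here a point is \emph{wandering} if it has a neighborhood which meets only finitely many of its translates.

\begin{rmk}
\quad
\begin{enumerate}[(1)]
\item By (i), the joint spectrum has no atoms as soon as the Zariski dense group $\Gamma$ preserves a non-empty proper closed subset of some flag manifold. Examples are the groups with a domain of discontinuity in a flag manifold, and the subgroups of $\mathrm{SL}(n,\R)$, $n\geq3$, which preserve a properly convex projective domain. For Zariski dense groups in higher rank, (ii) removes the word ``principal'' from \cite[Theorem 1.1]{WW}.
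\item The theorem fails in rank one, and hence also for products of rank one groups. Zariski density is needed as well. Let $\Gamma$ be a lattice in $H=\mathrm{SO}_0(p-1,q)\subseteq G=\mathrm{SO}_0(p,q)$, with $p>q+2$. The function $|x|^{2-p}$ on the hyperboloid $H\bs G=\{|x|^2-|y|^2=1\}$ lifts to a joint eigenfunction in $L^2(Z)$.
\item There are groups of infinite covolume which act minimally on $G/P$, see \cite{DH}. For these the question of Weich and Wolf is not answered here. Nor do we treat eigenfunctions of the Laplacian alone.
\end{enumerate}
\end{rmk}

\subsection{Methods}
The strategy is taken from the work of Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS} on discrete series for real spherical spaces. They write a discrete series as a quotient of a principal series, and compress a compactly supported test vector along a ray in $A$. Comparing the resulting leading term with volume growth makes the parameter negative. Rank one intertwining operators then carry this negativity along a gallery of Weyl chambers.

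For a discrete group two things change. First, the parameter $\lambda$ of an eigenfunction may be chosen dominant, and the intertwining operators need not be invertible. We replace them by integrals over Schubert cells, for which a support theorem holds at every dominant parameter (Proposition \ref{support}). It refines the uniqueness results of van den Ban and Schlichtkrull \cite{BS} used in \cite{WW}. Secondly, the volume estimate is valid only along rays which do not return in $\Gamma\bs G$. Negativity therefore becomes a recurrence statement (Theorem \ref{recurrence}). It implies that \emph{every} ray recurs in a flat which joins two opposite limit flags.

The second half of the paper shows that this is impossible for a group of the second kind. The relative positions of limit flags to a generic one form a subset $R$ of the Weyl group, which is closed under the Demazure product. If $R$ is large, then a holonomy argument fills the limit set with entire residues. This step is in the spirit of the rigidity theorems of Kleiner--Leeb \cite{KL} and Quint \cite{Q}; criteria for a full limit set in $\mathrm{SL}(3,\R)$ appear in \cite{DH}. If $R$ is small, then we find a non-recurrent ray, by an argument related to the construction of domains of discontinuity in \cite{KLP}.

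\section{Notions and generalities}

Let $\Pi$ be the set of simple restricted roots, $\af^+$ the closed positive chamber, $W$ the Weyl group, $w_0$ its longest element and $\iota=-w_0$. We let $\iota$ act on $W$ by conjugation with $w_0$, and represent elements of $W$ in $K$. For $J\subseteq\Pi$ we have the subgroup $W_J$ with longest element $w_J$, the permutation $\iota_J=-w_J$ of $J$, and the opposite parabolic subgroups $P_J=L_JU_J$ and $L_J\ol U_J$. The sets $gP_J/P$ are the \emph{$J$-residues}. For $X\in\af$ let $U_X$ be the unipotent group whose Lie algebra is the sum of the positive eigenspaces of $\operatorname{ad}X$.

\subsection{Schubert cells and the Demazure product}
Put $C_w=NwP/P$ and $\partial C_w=\bigcup_{y<w}C_y$, where $<$ is the Bruhat order. Put $N_w=N\cap w\ol Nw^{-1}$ and $\ol N_w=\ol N\cap w\ol Nw^{-1}$.

We write $D_L(w),D_R(w)\subseteq\Pi$ for the left and right descent sets, and $\supp w$ for the set of simple roots in a reduced word. The Demazure product $u*w$ is the common maximum of $\{uw'\mid w'\le w\}$ and $\{u'w\mid u'\le u\}$. For $n$ in a dense Zariski open subset of $N$ one has $unw\in P(u*w)P$. The corresponding minima are
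\begin{equation}\label{down}
\begin{aligned}
u\triangleleft w&=\min\{uw'\mid w'\le w\}=w_0\big((w_0u)*w\big),\\
u\triangleright w&=\min\{u'w\mid u'\le u\}=w_0\big(\iota(u)*(w_0w)\big),
\end{aligned}
\end{equation}
see \cite{He}. The Demazure powers of $u$ stabilize at $w_{\supp u}$. We have $D_L(u*w)\supseteq D_L(u)$ and $D_L(w_0w)=\Pi\setminus\iota D_L(w)$, and therefore
\begin{equation}\label{descent}
D_L(u\triangleright w)\cap D_L(u)=\emptyset .
\end{equation}
If $\supp u=\Pi$ and $w\ne e$, then $u\triangleright w<w$.

\subsection{Limit sets and recurrence}
Two flags $x,x'\in G/P$ are \emph{opposite} if $(x,x')=(gP,gw_0P)$ for some $g\in G$. An element $\gamma$ is \emph{loxodromic} if $g^{-1}\gamma g\in M\exp(\operatorname{int}\af^+)$ for some $g$. We then put $(\gamma^+,\gamma^-)=(gP,gw_0P)$.

Let $\Gamma$ be Zariski dense. By \cite{Ben}, there is a Zariski dense, closed, $\Gamma$-invariant set $\Lambda\subseteq G/P$, the \emph{limit set}, which is contained in every non-empty closed invariant set. The pairs $(\gamma^+,\gamma^-)$ with $\gamma\in\Gamma$ loxodromic are dense in $\Lambda\times\Lambda$. Every non-empty open subset of $\Lambda$ is Zariski dense in $G/P$, since finitely many of its translates cover $\Lambda$.

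\begin{definition}\label{def rec}
Let $g\in G$ and $0\neq X\in\af$. The pair $(g,X)$ is \emph{recurrent} if there are distinct elements $\gamma_j\in\Gamma$ with
$$
g^{-1}\gamma_jg=c_jq_jd_j,\qquad c_j,d_j\to e,\qquad q_j\in\exp(r_jX)U_X,
$$
where either all $r_j=0$, or $r_j\to+\infty$.
\end{definition}

For $w\in W$, the pair $(g,X)$ is recurrent if and only if $(gw^{-1},wX)$ is.

\section{Eigenfunctions as quotients of principal series}

\subsection{Quotient morphisms}
Let $\pi_\lambda$ be the left regular representation on the smooth functions $v$ on $G$ with $v(gman)=a^{-\lambda-\rho}v(g)$. It is paired invariantly with $\pi_{-\lambda}$ by $\langle f,v\rangle=\int_Kfv$. With a suitable Haar measure this equals $\int_{\ol N}(fv)(g\ol n)\,d\ol n$ for every $g\in G$. Supports are taken in $G/P$. Let $1_\lambda\in\pi_\lambda$ be equal to $1$ on $K$. If $\re\lambda$ is dominant, then $1_\lambda$ is cyclic \cite{Kos,Hel}.

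Let $0\ne F\in L^2(Z)$ be a joint eigenfunction, and choose its parameter $\lambda$ with $\re\lambda$ dominant. By the mean value property, the diagonal matrix coefficient of $F$ is a multiple of the spherical function with parameter $\lambda$. Hence $F$ generates an irreducible subrepresentation $\mathcal H$ of $L^2(\Gamma\bs G)$. Further $-\ol\lambda\in W\lambda$, so that
\begin{equation}\label{hermitian}
w_0\re\lambda=-\re\lambda .
\end{equation}
The Harish-Chandra module of $\mathcal H$ is a quotient of that of $\pi_\lambda$. By the Casselman--Wallach theorem \cite[11.6.7]{Wal}, the quotient map extends continuously to $\pi_\lambda\to\mathcal H^\infty$. Composing with evaluation at $e$ gives the following.

\begin{lemma}\label{eta}
There is a non-zero continuous $\Gamma$-invariant functional $\eta$ on $\pi_\lambda$ such that $m_v(g):=\eta(gv)$ belongs to $L^2(\Gamma\bs G)$ for all $v\in\pi_\lambda$.
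\end{lemma}

We view $\eta$ as a generalized vector of $\pi_{-\lambda}$ and put $S=\supp\eta$. For $\psi\in C_c^\infty(G)$ define $f_\psi\in\pi_{-\lambda}$ by $f_\psi(h)=\int_G\psi(g)\eta(gh)\,dg$. Then
\begin{equation}\label{smoothing}
\langle f_\psi,v\rangle=\int_G\psi(g)m_v(g)\,dg,\qquad \supp f_\psi\subseteq(\supp\psi)^{-1}S .
\end{equation}

\subsection{Integrals over Schubert cells}
For $f\in\pi_{-\lambda}$ and $w\in W$ let
$$
\Oc_w(f)=\{g\in G\mid g\,\partial C_w\cap\supp f=\emptyset\}.
$$
This set is open and right $P$-invariant. On it we define
$$
\I_wf(g)=\int_{N_w}f(gnw)\,dn .
$$
The integrand has compact support, locally uniformly in $g$. Thus $\I_wf$ is smooth, and a change of variables gives $\I_wf(gman)=a^{w\lambda-\rho}\I_wf(g)$.

\begin{prop}\label{support}
Let $\re\lambda$ be dominant. If $\I_wf$ vanishes on an open set $\Oc\subseteq\Oc_w(f)$, then $f$ vanishes on $\Oc C_w$.
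\end{prop}

\begin{proof}
We use induction on the length of $w$, the case $w=e$ being trivial. Write $w=sy$ with $y<w$ and $s$ the reflection in $\alpha\in\Pi$. Put $P_\alpha=P_{\{\alpha\}}$. The set $P_\alpha\partial C_y$ is the union of the cells $C_{y'}$ and $C_{sy'}$ with $y'<y$, and so it lies in $\partial C_w$. Hence $\Oc P_\alpha\subseteq\Oc_y(f)$. Since $N_w=N_s\cdot sN_ys^{-1}$, we have, for suitable Haar measures,
$$
\I_wf(g)=\int_{N_s}\I_yf(gns)\,dn\qquad(g\in\Oc).
$$
Moreover $\I_yf=0$ on $\Oc$, because $C_y\subseteq\partial C_w$.

Let $G_\alpha$ be the connected rank one subgroup attached to $\alpha$, and let $g\in\Oc$. The function $\I_yf(g\,\cdot)$ on $G_\alpha$ belongs to the principal series with parameter $-y\lambda|_{\R\alpha^\vee}$. As $y^{-1}\alpha>0$, we have $\re y\lambda(\alpha^\vee)\ge0$. This function and its image under $\I_s$ both vanish near $e$, so it is zero by Lemma \ref{rank one} in the appendix. Since $P_\alpha=G_\alpha P$, it follows that $\I_yf=0$ on $\Oc P_\alpha$. By induction $f$ vanishes on $\Oc P_\alpha C_y\supseteq\Oc C_w$.
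\end{proof}

\section{Principal asymptotics}

The next result is the counterpart of \cite[Theorem 5.1]{KKOS}, with a Schubert cell in place of an orbit of a spherical subgroup. For $\chi\in C_c^\infty(G)$ we write $\chi v=\int_G\chi(g)\,gv\,dg$.

\begin{theorem}\label{asymptotics}
Let $f\in\pi_{-\lambda}$ satisfy $e\in\Oc_w(f)$ and $\I_wf(e)\ne0$. Let $X\in\af^+$, put $a_t=\exp(tX)$, and let $B$ be a neighborhood of $e$. Then there exist $v\in\pi_\lambda$ and $\chi\in C^\infty_c(G)$, supported in $B$, such that
$$
\lim_{t\to\infty}e^{-t(w\lambda-\rho)(X)}\langle f,a_t\chi v\rangle
$$
exists and is non-zero.
\end{theorem}

\begin{proof}
We use the chart $(\ol n,n)\mapsto\ol nnwP$ on $\ol N_w\times N_w$. Choose a relatively compact open neighborhood $\Omega$ of $e$ in $\ol N_w$, with closure in $\Oc_w(f)$, such that $a_t\Omega a_t^{-1}\subseteq\Omega$ for $t\ge0$. There is a compact set $D\subseteq N_w$ such that $f(\ol nnw)=0$ for $\ol n\in\Omega$ and $n\notin D$.

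Let $v$ have compact support in $\Omega C_w$. For $a=a_t$ we have
$$
v(a^{-1}\ol nnw)=a^{w\lambda+w\rho}\,v(a^{-1}\ol na\cdot a^{-1}na\cdot w).
$$
The substitution $\ol n\mapsto a\ol na^{-1}$ has Jacobian $a^{-\rho-w\rho}$ on $\ol N_w$. Hence
$$
\langle f,av\rangle=a^{w\lambda-\rho}\int_\Omega\int_D f(a\ol na^{-1}nw)\,v(\ol na^{-1}naw)\,dn\,d\ol n .
$$
As $t\to\infty$, the elements $a\ol na^{-1}$ and $a^{-1}na$ converge to the components $p(\ol n)$ and $p(n)$ in the centralizer of $X$. By dominated convergence the double integral tends to
$$
L(v)=\int_\Omega\int_Df\big(p(\ol n)nw\big)\,v\big(\ol n\,p(n)w\big)\,dn\,d\ol n .
$$
Take $v(\ol nnw)=v_1(\ol n)v_2(n)$ with $v_2=1$ on $p(D)$. Then $L(v)=\int v_1(\ol n)\,\I_wf(p(\ol n))\,d\ol n$, which is non-zero if $v_1$ is close to the Dirac measure at $e$. If $\chi$ is close to the Dirac measure as well, then $\chi v$ has compact support in $\Omega C_w$ and $L(\chi v)\ne0$.
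\end{proof}

\section{Negativity and recurrence}

We keep $\lambda$, $\eta$ and $S$ from Lemma \ref{eta}. The following theorem holds for every discrete subgroup $\Gamma$.

\begin{theorem}\label{recurrence}
If $gP\in S$, $0\neq X\in\af$ and $\re\lambda(X)\ge0$, then $(g,X)$ is recurrent.
\end{theorem}

\begin{proof}
Choose $w$ with $Y:=wX\in\af^+$, and put $k=gw^{-1}$ and $a_t=\exp(tY)$. We must show that $(k,Y)$ is recurrent. The set $kC_w$ meets $S$. Let $y\le w$ be minimal such that $kC_y$ meets $S$. Then $k\,\partial C_y\cap S=\emptyset$. Since $\re\lambda$ is dominant and $y\le w$,
\begin{equation}\label{monotone}
\re y\lambda(Y)\ge\re w\lambda(Y)=\re\lambda(X)\ge0 .
\end{equation}
Let $B$ be a compact symmetric neighborhood of $e$, so small that $kB\,\partial C_y\cap S=\emptyset$ and $B^2\subseteq\ol NP$.

Since $kC_y$ meets $S$, there is a test function $\psi$, supported in the interior of $kB$, such that $f_\psi$ does not vanish on $C_y$. By \eqref{smoothing} we have $e\in\Oc_y(f_\psi)$. By Proposition \ref{support}, $\I_yf_\psi$ does not vanish identically near $e$. After a small right translation of $\psi$ we may assume $\I_yf_\psi(e)\neq0$. Take $v$ and $\chi$ from Theorem \ref{asymptotics}, and put
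$$
\varphi_t(h)=\int_G\psi(x)\chi(a_t^{-1}x^{-1}h)\,dx .
$$
This function is supported in $E_t:=kBa_tB$, and $\int\varphi_tm_v=\langle f_\psi,a_t\chi v\rangle$. Its $L^1$-norm is bounded. Its supremum is at most a constant times the volume of $B^2\cap a_tB^2a_t^{-1}$, which is $O(e^{-2t\rho(Y)})$, as one sees in the coordinates $\ol NP$. Thus $\|\varphi_t\|_2^2=O(e^{-2t\rho(Y)})$. The Cauchy--Schwarz inequality and \eqref{monotone} now give a constant $c>0$ with
$$
\int_{E_t}|m_v|^2\ge c\,e^{2t\re y\lambda(Y)}\ge c\qquad(t\gg0).
$$

The sets $E_{i^2}$ are disjoint for large $i\in\mathbb N$, as their Cartan projections stay within bounded distance of $i^2Y$. So $m_v$ is not square integrable on their union $E$. But $m_v\in L^2(\Gamma\bs G)$. Hence $\gamma E\cap E\ne\emptyset$ for infinitely many $\gamma\in\Gamma$. Each pair $(i,l)$ accounts for only finitely many $\gamma$ with $\gamma E_{l^2}\cap E_{i^2}\ne\emptyset$. So there are infinitely many such $\gamma$ for which $i$ exceeds any given bound, and, after passing to $\gamma^{-1}$ if necessary, $i\ge l$. For these
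$$
k^{-1}\gamma k=b_1\,a_{i^2}\,b\,a_{l^2}^{-1}\,b_2\qquad(b_1,b_2\in B,\ b\in B^2).
$$
Write $b=\ol n\,m\,n$ with $\ol n\in U_{-Y}$, $m$ centralizing $Y$, and $n\in U_Y$. All three factors are small if $B$ is small. Then
$$
k^{-1}\gamma k=\big(b_1\cdot a_{i^2}\ol na_{i^2}^{-1}\cdot m\big)\cdot\big(a_{i^2-l^2}\cdot a_{l^2}na_{l^2}^{-1}\big)\cdot b_2 .
$$
The first and last factors are small, uniformly in $i$. The number $i^2-l^2$ is either zero or at least $2i-1$. Letting $B$ shrink to $e$ and passing to a subsequence, we obtain a sequence as in Definition \ref{def rec}.
\end{proof}

\begin{cor}\label{flat}
Let $\Gamma$ be Zariski dense, and assume that $L^2(Z)$ contains a non-zero joint eigenfunction. If $gP$ and $gw_0P$ lie in $\Lambda$, then $(g,X)$ is recurrent for every $X\ne0$.
\end{cor}

\begin{proof}
The set $S$ is non-empty, closed and invariant, so it contains $\Lambda$. By \eqref{hermitian}, Theorem \ref{recurrence} applies either to $(g,X)$ or to $(gw_0^{-1},w_0X)$.
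\end{proof}

\section{Relative positions in the limit set}

This section does not use the analysis above. From now on $\Gamma$ is Zariski dense and $|\Pi|\ge2$.

\subsection{Generic positions}
Let $\Lambda^{(2)}$ be the set of opposite pairs in $\Lambda$. For $u\in W$ put $c_u(gP,gw_0P)=guP$, and define
$$
R=\{u\in W\mid c_u(\Lambda^{(2)})\subseteq\Lambda\}.
$$

\begin{lemma}\label{R}
After conjugating $\Gamma$ in $G$, the following hold.
\begin{enumerate}[(i)]
\item $\Gamma$ contains an element $\gamma_0\in M\exp(\operatorname{int}\af^+)$, and $\Lambda\subseteq\bigcup_{u\in R}C_u$.
\item $e\in R$ and $w_0R=R$.
\item If $u,w\in R$, then $u*w$, $u\triangleleft w$ and $\iota(u)\triangleright w$ belong to $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The action of $\Gamma$ on $\Lambda^{(2)}$ is topologically transitive. Indeed, let $O_1\times O_1'$ and $O_2\times O_2'$ be non-empty open subsets. Choose a loxodromic $\gamma$ with $\gamma^+\in O_2$ and $\gamma^-\in O_1'$. Choose $x\in O_1$ opposite to $\gamma^-$, and $x'\in O_2'$ opposite to $\gamma^+$. For large $j$, the pair $(x,\gamma^{-j}x')$ lies in the first set, and its image under $\gamma^j$ lies in the second.

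Hence, for $u\notin R$, the closed invariant set $c_u^{-1}(\Lambda)$ is nowhere dense in $\Lambda^{(2)}$. Choose a loxodromic $\gamma_0$ whose fixed pair avoids these finitely many sets, and conjugate it into $M\exp(\operatorname{int}\af^+)$. If $z\in\Lambda\cap C_u$, then $\gamma_0^{-j}z\to uP=c_u(\gamma_0^+,\gamma_0^-)$. So this flag lies in $\Lambda$, and $u\in R$. This proves (i).

Part (ii) follows from $c_u(x',x)=c_{w_0u}(x,x')$.

For (iii), note that $uP\in\Lambda$, and that $unw_0P\in\Lambda$ for a Zariski dense set of $n\in N$. For these $n$ the flag $c_w(uP,unw_0P)=unwP$ lies in $\Lambda$, and generically it lies in $C_{u*w}$. So $u*w\in R$ by (i). The remaining claims follow from (ii) and \eqref{down}.
\end{proof}

We fix this conjugation. In particular $eP,w_0P\in\Lambda$. Put $\J=\{J\subseteq\Pi\mid w_J\in R\}$.

\begin{lemma}\label{lattice}
If $u\in R$, then $\supp u\in\J$. If $I,J\in\J$, then $I\cup J$, $I\cap J$ and $\iota_I(I\cap\iota J)$ belong to $\J$.
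\end{lemma}

\begin{proof}
Demazure powers give the first claim, and applied to $w_I*w_J$ it gives $I\cup J\in\J$. If $t\in R\cap W_I$, then $w_It=w_I\triangleleft t\in R$. Apply this to $t=w_I\triangleleft w_J=w_Iw_{I\cap J}$ and to $t=w_{\iota J}\triangleright w_I=w_{I\cap\iota J}\,w_I$.
\end{proof}

\subsection{Full residues}

\begin{prop}\label{holonomy}
Let $\emptyset\ne J\ne\Pi$, and assume that $J$ and $\iota J$ belong to $\J$. Then $\Lambda$ is a union of $J$-residues.
\end{prop}

\begin{proof}
Let $\sigma=P_J/P$, and let $\tau=L_Jw_0P/P$ be the $\iota J$-residue of $w_0P$. The $G$-translates of $(\sigma,\tau)$ are called opposite pairs of residues. Define the projection
$$
\pr_\sigma(nlw_0P)=lw_JP\qquad(n\in U_J,\ l\in L_J).
$$
It is continuous on the open set $P_Jw_0P/P$. We define it for all other residues by equivariance. The projections between two opposite residues are inverse to each other. For $x\in\sigma$ and $x'$ opposite to $x$, one has $\pr_\sigma(x')=c_{w_J}(x,x')$.

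The flags in $\Lambda$ opposite to a given flag are dense in $\Lambda$. Hence, by hypothesis, if opposite residues $\sigma',\tau'$ both meet $\Lambda$, then the projections restrict to bijections between $\Lambda\cap\sigma'$ and $\Lambda\cap\tau'$. An element $n'$ of the unipotent radical of the stabilizer of $\tau'$ fixes $\tau'$ pointwise. So it acts on $\sigma'$ as $\pr_{n'\sigma'}\circ\pr_{\tau'}$. If $n'\sigma'$ also meets $\Lambda$, then $n'$ therefore maps $\Lambda\cap\sigma'$ onto $\Lambda\cap n'\sigma'$.

Let $\lf$ be the sum of the non-compact simple ideals of the Lie algebra of $L_J$. These ideals correspond to the components of $J$, and $\sigma$ is the full flag manifold of $\lf$. For $(n,\ol n)\in U_J\times\ol U_J$ with
$$
n^{-1}\ol n=\ol n_1\,l\,n_1\in\ol U_JL_JU_J,
$$
put $h(n,\ol n)=\operatorname{Ad}(l)|_\lf$. This is a rational function with $h(e,e)=1$. Let $\mathcal P$ be the set of those $(n,\ol n)$ in its domain for which $n\tau$ and $\ol n\sigma$ meet $\Lambda$. The intersection of $\mathcal P$ with any neighborhood of $(e,e)$ is Zariski dense.

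Let $(n,\ol n)\in\mathcal P$. Apply the observation above first to $\ol n$, which maps $\sigma$ to $\ol n\sigma$, and then to $n\ol n_1^{-1}n^{-1}$, which maps $\ol n\sigma$ back to $\sigma$. The product is $nln_1$. So $h(n,\ol n)$ preserves $\Lambda\cap\sigma$.

The group generated by \emph{all} values of $h$ is normalized by the inner automorphisms of $\lf$. For $\beta\in\Pi\setminus J$ it contains the image of $\exp(\R\beta^\vee)$, by a computation in the copy of $\mathrm{SL}(2,\R)$ attached to $\beta$. Every component of $J$ is joined to such a $\beta$, because $\Pi$ is connected and $J\neq\Pi$. Hence this group contains all inner automorphisms of $\lf$.

Let $H\subseteq\operatorname{Aut}(\lf)$ be the closed subgroup generated by $h(\mathcal P)$, and $\hf\subseteq\lf$ its Lie algebra. By Zariski density, $\hf$ is stable under all values of $h$, so it is an ideal. For $(n,\ol n)\in\mathcal P$ near $(e,e)$, the element $h(n,\ol n)$ lies in the identity component of $H$. Thus it acts trivially on the complementary ideal. By Zariski density all values of $h$ do so, and hence $\hf=\lf$.

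Consequently $H$ is transitive on $\sigma$, and $\sigma\subseteq\Lambda$. The union of the $J$-residues contained in $\Lambda$ is now non-empty, closed and invariant. So it equals $\Lambda$.
\end{proof}

\subsection{Groups of the second kind}

\begin{prop}\label{dichotomy}
If $\Lambda\ne G/P$, then there is a proper subset $I\in\J$ of $\Pi$ such that every element of $R\setminus W_I$ has support $\Pi$.
\end{prop}

\begin{proof}
For $\alpha\in\Pi$ let $d(\alpha)$ be the smallest member of $\J$ containing $\alpha$. Choose $\alpha$ such that $J=d(\alpha)$ has maximal cardinality. If $J=\Pi$, then the union $I$ of all proper members of $\J$ misses $\alpha$, and it has the required property by Lemma \ref{lattice}.

Assume $J\ne\Pi$, and put $J'=d(\iota\iota_J\alpha)$. The set $\iota_J(J\cap\iota J')$ belongs to $\J$ and contains $\alpha$, so it equals $J$. Hence $\iota J\subseteq J'$, and by maximality $\iota J=J'\in\J$. By Proposition \ref{holonomy}, $\Lambda$ is a union of $J$-residues. In particular $s_\alpha\in R$, so that $J=\{\alpha\}$. By maximality $d(\beta)=\{\beta\}$ for every $\beta\in\Pi$. Proposition \ref{holonomy} now shows that $\Lambda$ is a union of $\{\beta\}$-residues for every $\beta$. Hence $\Lambda=G/P$, a contradiction.
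\end{proof}

\begin{lemma}\label{minimal element}
Let $I$ be as in Proposition \ref{dichotomy}, and assume $R\not\subseteq W_I\cup w_0W_I$. Then there is an element $u\in R\setminus(W_I\cup w_0W_I)$ such that $D:=D_R(u)$ satisfies
$$
D\cap I=\emptyset,\qquad D_L(u)=\iota D,\qquad D\cap\iota D=\emptyset .
$$
\end{lemma}

\begin{proof}
Put $R_1=R\setminus W_I$, and let $u\in R_1$ have minimal length. Since $u\triangleleft w_I\in R_1$, the element $u$ is minimal in $uW_I$. Thus $D\cap I=\emptyset$.

For $w\in R_1$, the element $\iota(w)\triangleright u\in R$ is shorter than $u$, so it lies in $W_I$. Hence $uW_I$ contains an element $\le\iota(w)^{-1}$, and therefore $u\le\iota(w)^{-1}$. For $w=u$ this gives $u=\iota(u)^{-1}$. It follows that $D_L(u)=\iota D$, and that $u\le w$ for all $w\in R_1$.

If $u\in w_0W_I$, then $w_0w\le w_0u\in W_I$ for all $w\in R_1$, contrary to the assumption. So $w_0u\in R_1$, and $D_L(w_0u)=\Pi\setminus D$.

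Let $t\in R_1$ have minimal length subject to $D_L(t)\cap D=\emptyset$. The element $u^{-1}\triangleright t=\iota(u)\triangleright t$ of $R$ is shorter than $t$, and by \eqref{descent} it has no left descent in $D$. So it lies in $W_I$, and $tW_I$ contains an element $\le u$. As $t\ge u$, we conclude that $tW_I=uW_I$. Hence $\iota D=D_L(u)\subseteq D_L(t)$, and this set is disjoint from $D$.
\end{proof}

\section{Minimality of the boundary action}

In view of Corollary \ref{flat}, the main point is the following theorem.

\begin{theorem}\label{geometric}
Let $\Gamma$ be conjugated as in Lemma \ref{R}. If $(e,X)$ is recurrent for every $X\ne0$, then $\Lambda=G/P$.
\end{theorem}

For the proof we assume that all $(e,X)$ are recurrent and that $\Lambda\ne G/P$. Let $I$ be as in Proposition \ref{dichotomy}.

If $\iota\ne1$, then the restricted root system has type $A_n$, $D_n$ ($n\ge5$ odd) or $E_6$. In these three cases, with Bourbaki's numbering, we put respectively
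$$
\Pi_1=\{\alpha_1,\alpha_n\},\qquad\{\alpha_1,\alpha_2\},\qquad\{\alpha_1,\alpha_2,\alpha_6\}.
$$

\begin{lemma}\label{big I}
If $\iota\neq1$, then $\Pi\setminus I\subseteq\Pi_1$.
\end{lemma}

\begin{proof}
Let $X$ be the first fundamental coweight. The group $U_X\subseteq N$ is abelian. Let $\beta_1$ be the highest root. It equals $\omega_1+\omega_n$ in type $A_n$, and $\omega_2$ otherwise. Define the root $\beta_2$ by $\beta_1+\beta_2=2\omega_1$ in type $D_n$, and by $\beta_1+\beta_2=\omega_1+\omega_6$ in type $E_6$. In type $A_n$ all terms with index $2$ are to be omitted.

The $\beta_i$ form a maximal strongly orthogonal set of roots of $U_X$, and they give commuting copies of $\mathrm{SL}(2,\R)$, with root vectors $E_i$. By the polar decomposition for the symmetric $R$-space $G/P_{\Pi\setminus\{\alpha_1\}}$ (see \cite{Tak}), every element of $U_X$ is conjugate under $Z_K(X)$ to $\exp(sE_1+tE_2)$ with $|s|\ge|t|$. Passing to a subsequence and changing $c_j,d_j$, we may thus assume that the recurrence of $(e,X)$ has the form
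$$
\gamma_j=c_j\,k\exp(r_jX)\exp(s_jE_1+t_jE_2)\,k^{-1}d_j,\qquad k\in Z_K(X),\quad|s_j|\ge|t_j| .
$$
The element $X-\frac12(\beta_1^\vee+\beta_2^\vee)$ centralizes both copies of $\mathrm{SL}(2,\R)$. Their Cartan decompositions give
\begin{gather*}
\exp(r_jX)\exp(s_jE_1+t_jE_2)=\kappa_j\exp(H_j)\kappa_j',\qquad\kappa_j,\kappa_j'\in K,\\
H_j=r_jX+\tfrac12(p_{1,j}-r_j)\beta_1^\vee+\tfrac12(p_{2,j}-r_j)\beta_2^\vee,\qquad p_{1,j}\ge p_{2,j}\ge r_j .
\end{gather*}
Here $H_j$ is dominant, it is annihilated by $\Pi\setminus\Pi_1$, and $p_{1,j}\to\infty$. After passing to a subsequence there are two cases.

\emph{Case 1: the type is $A_n$, or $p_{2,j}\to\infty$.} Then $\alpha_1(H_j)\to\infty$. Moreover, we may assume that $\kappa_j$ converges to an element of $M$. Indeed, an upper triangular matrix of large norm with second row of norm at most one has its leading left singular direction close to the first axis. We may also assume that $\kappa_j'$ converges, and that $\alpha(H_j)$ converges for $\alpha$ in a set $J$ and tends to infinity for $\alpha\notin J$. Thus
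$$
\Pi\setminus\Pi_1\subseteq J\subseteq\Pi\setminus\{\alpha_1\}.
$$
On $\ol U_JL_JP/P$ the maps $\exp(H_j)$ converge locally uniformly to a surjective algebraic map onto $P_J/P$. So the limits of $\gamma_jz$, for generic $z\in\Lambda$, form a Zariski dense subset of the residue $kP_J/P$, and they lie in $\Lambda$. A generic point of this residue lies in a cell $C_u$ with $J\subseteq D_R(u)$ and $\alpha_1\notin\supp u$. By Lemma \ref{R}(i) we have $u\in R$. Hence $J\subseteq\supp u\subseteq I$.

\emph{Case 2: the type is $D_n$ or $E_6$, and $p_{2,j}$ is bounded.} Then $r_j=0$ by Definition \ref{def rec}. Further $|s_j|\to\infty$, and we may assume that $k\exp(t_jE_2)k^{-1}\to b\in U_X$. Put $J=\Pi\setminus\{\alpha_2\}$, so that $s_{\beta_1}w_0=w_J$. Since $\exp(\R E_1)$ is central in $N$,
$$
\exp(s_jE_1)\,nw_0P\longrightarrow nw_JP=c_{w_J}(eP,nw_0P),
$$
locally uniformly in $n\in N$. Therefore $(kP,b)$ belongs to the set $\mathcal X$ of all $(x,g)\in G/P\times G$ with the following property: $c_{w_J}(x,gz)\in\Lambda$ whenever $z\in\Lambda$ and $gz$ is opposite to $x$.

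The set $\mathcal X$ is closed, and it is invariant under $(x,g)\mapsto(\gamma x,\gamma g\gamma^{-1})$ for $\gamma\in\Gamma$. As $\gamma_0^{-j}b\gamma_0^j\to e$, the set $\{x\mid(x,e)\in\mathcal X\}$ is non-empty. It is closed and invariant, so it contains $\Lambda$. This means that $w_J\in R$. Hence $J\subseteq I$.
\end{proof}

\begin{lemma}\label{two cosets}
One has $R\subseteq W_I\cup w_0W_I$.
\end{lemma}

\begin{proof}
If not, take $u$ and $D$ from Lemma \ref{minimal element}. Since $D$ is non-empty and disjoint from $\iota D$, we have $\iota\ne1$. By Lemma \ref{big I}, $D\subseteq\Pi_1$. So the type is $A_n$ or $E_6$, and $D=\{\beta\}$ with $\beta\in\{\alpha_1,\iota\alpha_1\}$. Thus $u$ has support $\Pi$, and it is minimal in $W_{\Pi\setminus\{\iota\beta\}}\,u\,W_{\Pi\setminus\{\beta\}}$.

For $\beta=\alpha_1$ the minimal elements of these double cosets are $e$ and $w_0w_{\Pi\setminus\{\beta\}}$, and in type $E_6$ also $s_6s_5s_4s_3s_1$. In type $E_6$ this is the splitting $27=10+16+1$. The case $\beta=\iota\alpha_1$ is symmetric. Only $w_0w_{\Pi\setminus\{\beta\}}$ has full support, so it equals $u$. Then $w_{\Pi\setminus\{\beta\}}\in R$, whence $I=\Pi\setminus\{\beta\}$ and $u\in w_0W_I$. This is a contradiction.
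\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}]
We identify $\af$ with $\af^*$. Let $\theta\neq0$ be a dominant weight fixed by $W_I$, to be chosen below. Replace $\theta$ by a multiple, so that by the Cartan--Helgason theorem it is the highest weight of an irreducible real representation $V$ whose highest weight space $V_\theta$ is a line. For $z=gP$ put $\xi_z=gV_\theta$. The lines $\xi_z$ with $z\in\Lambda$ span $V$.

If $z\in\Lambda$, then $\xi_z\subseteq NV_\theta$ or $\xi_z\subseteq NV_{w_0\theta}$, by Lemmas \ref{R} and \ref{two cosets}. Applying $\gamma_0^{-j}$ and letting $j\to\infty$, we obtain:
\begin{equation}\label{retract}
\text{a sum of weight spaces containing some $\xi_z$, $z\in\Lambda$, contains $V_\theta$ or $V_{w_0\theta}$.}
\end{equation}

Let $X\ne0$, and let $\gamma_j=c_jq_jd_j$ express the recurrence of $(e,X)$. The operator norms $\|\gamma_j\|$ on $V$ tend to infinity. Along a subsequence,
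$$
T=\lim\frac{\gamma_j}{\|\gamma_j\|}=\lim\frac{q_j}{\|\gamma_j\|}
$$
exists and is non-zero. If $z\in\Lambda$ and $T\xi_z\neq0$, then $T\xi_z=\xi_{z'}$ for some $z'\in\Lambda$. In particular the image of $T$ contains such a line. For $c\in\R$ let $V_{>c}\subseteq V_{\ge c}$ be the sums of the eigenspaces of $X$ with eigenvalue $>c$ and $\ge c$. The element $q_j$ preserves both, and acts on the quotient by $e^{cr_j}$.

\emph{Case 1: $\Pi\setminus I$ contains an orbit $\{\beta,\iota\beta\}$.} Take $\theta$ proportional to $\omega_\beta+\iota\omega_\beta$. Then $w_0\theta=-\theta$, and $V$ has a non-degenerate invariant bilinear form. Since the rank is at least two, we can choose $X\ne0$ with $\theta(X)=0$.

We have $TV_{\ge0}\subseteq V_{>0}$. By \eqref{retract}, $V_{>0}$ contains no line $\xi_z$ with $z\in\Lambda$. Hence $T$ annihilates the lines $V_{\pm\theta}\subseteq V_{\ge0}$, which belong to the limit flags $eP$ and $w_0P$. The same argument applies to the adjoint $T^*=\lim\gamma_j^{-1}/\|\gamma_j\|$. So the image of $T$ is orthogonal to $V_\theta$ and $V_{-\theta}$. But every line $\xi_z$ with $z\in\Lambda$ is equal to $V_\theta$ or lies in $NV_{-\theta}$. It therefore pairs non-trivially with $V_{-\theta}$ or with $V_\theta$. This is a contradiction.

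\emph{Case 2: $\Pi\setminus I$ contains no orbit of $\iota$.} By Lemma \ref{big I}, the type is $A_n$ or $E_6$, and $\Pi\setminus I=\{\beta\}$ with $\beta\in\{\alpha_1,\iota\alpha_1\}$. Take $\theta$ proportional to $\omega_\beta$, and put $X=-(\theta+w_0\theta)\neq0$.

The weights $\theta$ and $w_0\theta$ both attain the smallest eigenvalue $c<0$ of $X$ on $V$. In type $A_n$ this is clear. In type $E_6$ it holds because the inner products of $\omega_\beta$ with its conjugates are $\frac43,\frac13,-\frac23$, and the last value is taken at $w_0\omega_\beta$. As $r_j\ge0$, the elements $q_j$ are bounded on $V/V_{>c}$. Thus the image of $T$ lies in $V_{>c}$. This contradicts \eqref{retract}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Conjugate $\Gamma$ as in Lemma \ref{R}. By Corollary \ref{flat} and Theorem \ref{geometric} we have $\Lambda=G/P$. This is (i).

Corollary \ref{flat} now shows that every pair $(g,X)$ is recurrent. Every boundary point of either compactification has the form $gp$, where $p$ is fixed by $\exp(\R X)U_X$ for some $X\ne0$. In the notation of Definition \ref{def rec}, the element $\gamma_j$ maps $gd_j^{-1}p$ to $gc_jp$. Both sequences converge to $gp$, so this point is not wandering.
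\end{proof}

\appendix
\section{Uniqueness in rank one}

In this appendix $G$ is connected semisimple with finite center and real rank one. Let $\alpha$ be the simple root and $s$ the reflection. We identify $\af_\C^*$ with $\C$ by $\alpha\mapsto1$.

\begin{lemma}\label{rank one}
Let $\re\nu\ge0$ and $f\in\pi_{-\nu}$. If $f$ and $\I_sf$ both vanish near $e$, then $f=0$.
\end{lemma}

\begin{proof}
Consider the Poisson transform $\Phi(g)=\langle f,g1_\nu\rangle$. For $a\in A$ put $y=a^{-\alpha}$. Write $n=\exp(Y_1+Y_2)$ with $Y_i$ in the root space of $i\alpha$. Computing the pairing on the open cell $NsP$, we find $\Phi(\ol na)=y^{\rho+\nu}\phi(\ol n,y)$, where
$$
\phi(\ol n,y)=\int_Nf(\ol nns)\,1_\nu\big(\exp(yY_1+y^2Y_2)s\big)\,dn .
$$
For $\ol n\in\ol N$ near $e$ the integrand has compact support, uniformly in $\ol n$, and $1_\nu$ is real analytic. So $\phi$ is smooth in $(\ol n,y)$ and real analytic in $y\in\R$. Let $\phi_j(\ol n)$ be its Taylor coefficients at $y=0$. Then $\phi_0=\I_sf=0$.

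With a suitable normalization, the Laplacian of $G/K$ in these coordinates is
$$
(y\partial_y)^2-2\rho\,y\partial_y+y^2D_1+y^4D_2,
$$
where $D_1,D_2$ are differential operators on $\ol N$. The function $\Phi$ is an eigenfunction with eigenvalue $\nu^2-\rho^2$. Hence
$$
j(j+2\nu)\phi_j=-D_1\phi_{j-2}-D_2\phi_{j-4},
$$
with $\phi_j=0$ for $j<0$. As $j(j+2\nu)\ne0$ for $j\ge1$, all $\phi_j$ vanish near $e$. So the real analytic function $\Phi$ vanishes on an open set, and hence everywhere. Since $1_\nu$ is cyclic, $f=0$.
\end{proof}

\end{document}
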